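\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\dmin}{\delta_{\min}}
\newcommand{\dmax}{\delta_{\max}}
\newcommand{\fl}[1]{\left\lfloor #1\right\rfloor}

\begin{document}

\title{Torus knots, the $\delta$-grading, and Khovanov width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the width of the Khovanov homology of every torus knot. The same formula is an upper bound for every torus link, and it shows that an inequality of Sto\v{s}i\'c is always an equality.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Lee \cite{Lee}, the Khovanov homology $Kh^{i,j}(L)$ of a non-split alternating link occupies only two values of the grading $\delta=j-2i$. For any link $L$, let $\dmin(L)$ and $\dmax(L)$ be the extreme values of $\delta$ on the support of $Kh(L)$. The \emph{Khovanov width} of $L$ is
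$$w(L)=\tfrac12\big(\dmax(L)-\dmin(L)\big)+1.$$

Building on the spanning tree complexes of \cite{CK,CKS,Wehrli}, Dasbach and Lowrance \cite{DL} read off the range of $\delta$ from a diagram. If $D$ is a connected diagram of $L$ with $n_\pm$ positive and negative crossings, and with $s_A$ and $s_B$ circles in its all $A$ and all $B$ states, then
\begin{equation}\label{eq:DL}
s_B-n_--2\;\le\;\dmin(L)\;\le\;\dmax(L)\;\le\; n_+-s_A+2 .
\end{equation}
They showed that the same data confine the $\delta$-grading of knot Floer homology, and they deduced lower bounds for the Turaev genus $g_T$.

For the standard diagram of the torus link $T(p,q)$ the right end of \eqref{eq:DL} is sharp, but the left end is far from the truth. The width of torus knots has been known only in special cases. The homology of $T(3,q)$ was computed by Turner \cite{Turner} and Sto\v{s}i\'c \cite{Stosic}. For torus knots on at most six strands, diagrams of small Turaev genus or dealternating number give the width exactly or up to a bounded error \cite{BFLZ,JLPZ}. Sto\v{s}i\'c \cite[Corollary 5]{Stosic} proved that
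\begin{equation}\label{eq:stosic}
w\big(T(2a,2ab)\big)\ge a(a-1)b+2 .
\end{equation}
Baader, Feller, Lewark and Zentner \cite{BFLZ} raised the question of whether \eqref{eq:stosic} is sharp, and showed that it is asymptotically sharp on four and six strands. They also predicted that the ratio of the width of $T(n,n)$ to its crossing number tends to $1/4$.

We determine the width of all torus knots. Dissect a $p\times q$ rectangle into squares by repeatedly cutting off the largest possible square, as in the Euclidean algorithm. Let $m_1,\dots,m_N$ be the side lengths of the squares, and set
$$W(p,q)=\sum_{i=1}^N\fl{\frac{(m_i-1)^2}{4}}.$$

\begin{theorem}\label{thm:main}
Let $p$ and $q$ be positive integers, and take coefficients in $\Z$ or in any field. If $T(p,q)$ is a knot, then
$$w\big(T(p,q)\big)=W(p,q)+2 .$$
In general, if $r=\gcd(p,q)$, then
$$W(p,q)+2-\fl{r/2}\;\le\; w\big(T(p,q)\big)\;\le\; W(p,q)+2 .$$
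\end{theorem}

\begin{corollary}\label{cor:main}
For integral Khovanov homology, \eqref{eq:stosic} is an equality for all $a,b\ge1$. Moreover, the ratio of the width of $T(p,q)$ to its crossing number tends to $1/4$ as $\min(p,q)\to\infty$.
\end{corollary}

For the remaining torus links with several components we do not remove the error term $\fl{r/2}$.

The proof resembles that of \eqref{eq:DL}. There, one resolves the crossings of a fixed diagram and follows $\delta$ until only spanning trees are left. We follow $\delta$ in the same way, but we simplify the link by an isotopy after each resolution. This is possible inside a family of links that are drawn with straight lines on a Heegaard torus. The opposite bound comes from comparing the $\delta$-gradings of Khovanov and knot Floer homology, through Dowlin's spectral sequence \cite{Dowlin}.

The closest earlier work is that of Ren \cite{Ren}, who refined Sto\v{s}i\'c's induction to restrict the support of $Kh(T(n,n))$ and $Kh(T(n+1,n))$. The width of those two families, and with it the limit for $T(n,n)$, can as far as we can tell be extracted from his results, and we claim no priority for them. The description of $1$-bridge braids by straight lines is used by Greene, Lewallen and Vafaee \cite{GLV}. Our resolutions are related to the product-to-sum formula of Frohman and Gelca \cite{FG} and to Batson's pinch move \cite{Batson}. Moving a line across lattice points is also the basis of Mellit's computation of the triply graded homology of torus knots \cite{Mellit}. On the Floer side, the recursion of Feller and Krcatovich \cite{FK} shows that $W(p,q)=\tau+\Upsilon(1)$ for torus knots.

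Section \ref{sec:delta} collects what we need about the $\delta$-grading. In Section \ref{sec:links} we construct the family of links and identify their resolutions. Section \ref{sec:stair} studies the function that will bound $\dmin$. Theorem \ref{thm:main} is proved in Section \ref{sec:width}, and Section \ref{sec:examples} contains examples and the proof of Corollary \ref{cor:main}.

\section{Knot homology and the $\delta$-grading}\label{sec:delta}

\subsection{Khovanov homology}
We use unreduced homology with the gradings of \cite{Khovanov}, so the unknot $U$ has generators at $(i,j)=(0,\pm1)$. Our $\delta$ is twice that of \cite{DL}. Coefficients are in $\Z$ or a field. By the universal coefficient theorem, the support of $Kh(L)$ always contains the support of $Kh(L;\Q)$.

The definitions give $\dmin(L\sqcup U)=\dmin(L)-1$. If $L'$ is obtained from $L$ by reversing the orientation of a sublink $J$, then the complex changes only by a shift, and
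\begin{equation}\label{eq:reverse}
\dmin(L')=\dmin(L)-2\lk(J,L\setminus J).
\end{equation}

Suppose that a positive crossing is chosen in a diagram of $L$. Let $L_A$ be the oriented resolution and $L_B$ the other one. If the two strands at the crossing lie on one component, let $J$ be one of the two components of $L_A$ created there, and set $e=2\lk(J,L_A\setminus J)$. Otherwise, let $J$ be one of the two components of $L$ at the crossing, and set $e=2\lk(J,L\setminus J)-1$. In both cases orient $L_B$ by reversing the orientation along $J$.

\begin{lemma}\label{lem:skein}
With this notation,
$$\dmin(L)\ge\min\{\dmin(L_A)+1,\ \dmin(L_B)+e\}.$$
\end{lemma}

\begin{proof}
Among the remaining crossings, those that change sign are the crossings of $J$ with the rest of the link, and their signed count is $e$. Hence the diagram of $L_B$ has $e$ more negative crossings than that of $L$. Splitting the cube of resolutions at the chosen crossing gives the exact sequence (see \cite{Turner})
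$$Kh^{i-e-1,\,j-3e-2}(L_B)\longrightarrow Kh^{i,j}(L)\longrightarrow Kh^{i,\,j-1}(L_A).$$
The outer groups have $\delta$-gradings $j-2i-e$ and $j-2i-1$.
\end{proof}

The upper end of the range is well known for torus links. We include the argument, since it resembles what follows.

\begin{proposition}\label{prop:top}
For all $p,q\geq1$ we have $\dmax(T(p,q))=(p-1)(q-1)+1$.
\end{proposition}

\begin{proof}
We first prove the right inequality of \eqref{eq:DL}, by induction on the number of crossings. For a diagram $D$, the quantity $u(D)=\dmax-n_+(D)$ does not depend on the orientation, and the exact sequence gives $u(D)\le\max\{u(D_A),u(D_B)-1\}$. We claim that $u(D)\le2-s_A(D)$ when $D$ is connected. If all crossings are nugatory, then $D$ represents the unknot and $s_A=n_++1$, so equality holds. Otherwise resolve a crossing that is not nugatory. Both resolutions are connected, $s_A(D_A)=s_A(D)$ and $s_A(D_B)\ge s_A(D)-1$, and the claim follows.

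The standard braid diagram of $T(p,q)$ has $n_+=(p-1)q$ and $s_A=p$, which gives the upper bound. For a non-split closed positive braid, $Kh^{0,j}$ has rank one at $j=n_+-s_A+2$ \cite{Patterns}, so the bound is attained.
\end{proof}

\subsection{Knot Floer homology}
Let $p$ and $q$ be coprime, let $g=(p-1)(q-1)/2$, and let $S\subset\Z_{\ge0}$ be the semigroup generated by $p$ and $q$. For $v\in\Z$ set
$$h(v)=g-v+2\,\#\{s\in S: s<v\}.$$
Thus $h(0)=g$, and $h(v+1)-h(v)$ equals $1$ if $v\in S$ and $-1$ otherwise. We use two published results.

\begin{theorem}[Ozsv\'ath, Szab\'o \cite{OS}; see \cite{BL} for this form]\label{thm:OS}
If $v\in S$ and $v-1\notin S$, then $\widehat{HFK}(T(p,q);\Q)$ is non-zero in Alexander grading $g-v$ and Maslov grading $-2\,\#\{s\in S:s<v\}$.
\end{theorem}

\begin{theorem}[Dowlin \cite{Dowlin}]\label{thm:Dowlin}
For a knot $K$, there is a spectral sequence from the reduced Khovanov homology $\widetilde{Kh}(K;\Q)$ to $\widehat{HFK}$ of the mirror of $K$, with rational coefficients. It respects the relative $\delta$-gradings, which are $j/2-i$ and the Alexander grading minus the Maslov grading.
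\end{theorem}

\begin{proposition}\label{prop:floer}
If $p$ and $q$ are coprime, then $\dmin(T(p,q))\le 2\min h-1$.
\end{proposition}

\begin{proof}
It suffices to work over $\Q$. The difference of the two gradings in Theorem \ref{thm:OS} is $h(v)$. Both $v=0$ and any point at which $h$ is minimal satisfy the hypothesis of that theorem. By Theorem \ref{thm:Dowlin}, the extreme values $\delta_0\le\delta_1$ of $j-2i$ on $\widetilde{Kh}$ therefore satisfy $\delta_1-\delta_0\ge2(g-\min h)$.

In the long exact sequence
$$\widetilde{Kh}^{i-1,j-1}\to\widetilde{Kh}^{i,j+1}\to Kh^{i,j}\to\widetilde{Kh}^{i,j-1}\to\widetilde{Kh}^{i+1,j+1},$$
the connecting maps preserve $\delta$ and raise $i$. So a class of least $i$ on the diagonal $\delta_0$ has non-zero image in $Kh$, and a class of greatest $i$ on the diagonal $\delta_1$ lifts to $Kh$. Hence $\dmin\le\delta_0-1$ and $\dmax\ge\delta_1+1$. Since $\dmax=2g+1$, the result follows.
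\end{proof}

\section{Links near a Heegaard torus}\label{sec:links}

\subsection{Construction of the links}
Write $S^3=V\cup V'$, where $V$ and $V'$ are solid tori meeting in $\Sigma=\R^2/\Z^2$. Choose coordinates $(x,y)$ so that the circles with $x$ constant bound disks in $V$ and those with $y$ constant bound disks in $V'$. Orient $S^3$ so that the closed line of slope $l/k>0$ is the positive torus knot $T(k,l)$. Let $M$ be the circle $x=0$, and fix a round meridian disk of $V$ bounded by $M$.

Suppose that $\Lambda\subset\Sigma$ is a compact $1$-manifold with exactly two endpoints, both on $M$. The \emph{closure} of $\Lambda$ is the link obtained by joining the endpoints by a chord of the meridian disk. An isotopy of $\Lambda$ in $\Sigma$ that keeps the endpoints on $M$ induces an isotopy of the closure.

Fix an integer $p\ge1$. A \emph{wall} is a positive fraction with denominator at most $p$. A \emph{chamber} is a component of the complement of the walls in $(0,\infty)$. For $\theta$ in a chamber and $1\le n\le p$, the segment
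$$\{(x,\theta x): 0\le x\le n\}$$
is embedded in $\Sigma$. Let $K(\theta,n)$ be its closure, oriented by increasing $x$. This is a $1$-bridge braid on $n$ strands, and it depends only on $n$ and the chamber of $\theta$. In the first chamber $(0,1/p)$ it is the closure of $\sigma_1\cdots\sigma_{n-1}$, which is the unknot.

Now fix a wall $l/k$ in lowest terms. Choose $0<\eta<1/(4kp)$ so small that $\theta_\pm=l/k\pm\eta$ lie in the two adjacent chambers. Put $K_n^\pm=K(\theta_\pm,n)$. Let $K^\pm_{-n}$ be $K_n^\pm$ with its orientation reversed, and let $K_0^\pm$ be a small trivial circle in $V$.

Let $\gamma$ be the closed line of slope $l/k$, oriented by increasing $x$. For $|n|\le p$ and $t\ge0$, define $L^\pm(n,t)$ to be the union of $K_n^\pm\subset V$ with $t$ parallel copies of $\gamma$ on a torus concentric with $\Sigma$ inside $V'$. We have
\begin{equation}\label{eq:lk}
\lk(K_n^\pm,\gamma)=nl,
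\end{equation}
and two copies of $\gamma$ have linking number $kl$.

It is convenient to work in the annulus $\mathcal A\subset\Sigma$ parametrized by
$$(x,u)\mapsto (x,\ lx/k+u),\qquad x\in\R/k\Z,\quad |u|<1/(2k).$$
The circle $M$ meets $\mathcal A$ in the segments $x\in\Z$, and the circles with $u$ constant are copies of $\gamma$. The knot $K^\pm_n$ is the closure of the \emph{spiral} $u=\pm\eta x$, $0\le x\le n$. Translating a spiral by an integer in $x$, or by any amount in $u$, amounts to a rotation of $V$ about its core, and does not change the closure.

\begin{lemma}\label{lem:short}
If $0\le n\le k$, then $L^+(n,t)=L^-(n,t)$. Moreover, $L^\pm(k,t)$ is the torus link $T((t+1)k,(t+1)l)$, and $L^\pm(0,t+1)=L^\pm(k,t)\sqcup U$.
\end{lemma}

\begin{proof}
For $0<n<k$ both spirals are isotopic to the arc $u=0$, $0\le x\le n$. For $n=k$ the chord can be pushed onto the short segment of $M$ between the endpoints. This gives a simple closed curve in $\Sigma$ parallel to $\gamma$. The remaining statements follow from the definitions.
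\end{proof}

\subsection{Resolving a crossing}
The family is closed under resolution in the following sense.

\begin{proposition}\label{prop:resolve}\leavevmode
\begin{enumerate}
\item If $k<n\le p$ and $t\ge0$, then $L=L^+(n,t)$ has a positive crossing of $K_n^+$ with itself such that
$$L_A=L^+(n-k,t+1)\quad\text{and}\quad L_B=L^+(n-2k,t).$$
\item If $1\le n\le p-k$ and $t\ge1$, then $L=L^-(n,t)$ has a positive crossing of $K_n^-$ with a copy of $\gamma$ such that
$$L_A=L^-(n+k,t-1)\quad\text{and}\quad L_B=L^-(n-k,t-1).$$
\end{enumerate}
In both cases $L_B$ is oriented as in Lemma \ref{lem:skein}, with $J$ a copy of $\gamma$.
\end{proposition}

\begin{proof}
In case (1), let $\Lambda$ be the spiral. In case (2), move one copy of $\gamma$ onto the circle $u=-\eta(n+k)$ of $\mathcal A$, and let $\Lambda$ be the union of the spiral and this circle. The other copies of $\gamma$ stay in $V'$ and are not involved.

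Let $z$ and $z'$ be the initial and terminal points of the spiral. Travel from $z'$ along $M$ in the direction of decreasing $u$. Let $c$ be the first point of $\Lambda$ that is met, and let $z''$ be a point just beyond $c$. In case (1), $c$ is the point of the spiral with parameter $n-k$. In case (2), $c$ lies on the circle.

Isotope the chord within the meridian disk so that it follows the segment $z'z''$ just inside $V$, and then runs from $z''$ to $z$. Seen from $V'$, this creates a crossing at $c$. Regard $L$ as a closed braid with $x$ as time. At $c$ one strand passes another on the inner side, in the direction of decreasing $y$. The vector between them thus makes a half turn in the direction of increasing $y$. This is the sense in which the strands of a positive torus link turn, so the crossing is positive. Each resolution is the closure of a $1$-manifold in $\mathcal A$ with endpoints $z$ and $z''$.

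The oriented resolution joins $z'$ to the strand leaving $c$, and joins the strand arriving at $c$ to $z''$. In case (1), the last turn of the spiral closes up to a curve parallel to $\gamma$, which we push into $V'$. What is left is a spiral of length $n-k$. In case (2), the spiral is prolonged by one turn in the direction of decreasing $u$, and so has length $n+k$. This identifies $L_A$.

The other resolution joins $z'$ to the strand arriving at $c$, and joins the strand leaving $c$ to $z''$. Put $n'=n-k$ in case (1) and $n'=n$ in case (2). The resulting arc runs forward along the spiral from $x=0$ to $x=n'$ and makes a U-turn. It then runs backward for one full turn, from $x=n'$ to $x=n'-k$, and ends at $z''$. The backward part is the reversed copy of $\gamma$. Over the interval $\max\{0,n'-k\}\le x\le n'$, the forward and backward parts bound a strip in $\mathcal A$ whose interior is disjoint from the arc. Push the U-turn back through this strip. There are three possible outcomes.

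If $n'>k$, we are left with the spiral of length $n'-k$, followed by a segment of $M$. If $n'<k$, we are left with a segment of $M$, followed by a backward run of length $k-n'<k$. In these two cases the segment is removed by sliding an endpoint along $M$. If $n'=k$, only a segment of $M$ remains, and its closure is a trivial circle in the meridian disk. In all three cases the closure is $K^\pm_{n'-k}$, which identifies $L_B$.
\end{proof}

\subsection{The normalized $\delta$-grading}
Define
$$d^\pm(n,t)=\dmin\big(L^\pm(n,t)\big)-\frac{l}{2k}(n+tk)^2 .$$
By \eqref{eq:reverse} and \eqref{eq:lk}, reversing $K_n^\pm$ lowers $\dmin$ by $2nlt$. It lowers the subtracted term by the same amount, so $d^\pm(-n,t)=d^\pm(n,t)$.

\begin{corollary}\label{cor:rec}
Under the hypotheses of parts (1) and (2) of Proposition \ref{prop:resolve}, respectively,
\begin{align}
d^+(n,t)&\ge\min\{d^+(n-k,t+1)+1,\ d^+(|n-2k|,t)\},\label{eq:plus}\\
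d^-(n,t)&\ge\min\{d^-(n+k,t-1)+1,\ d^-(|n-k|,t-1)-1\}.\label{eq:minus}
\end{align}
\end{corollary}

\begin{proof}
Let $P=n+tk$. The corresponding quantity is $P$ for $L_A$ and $P-2k$ for $L_B$. In both cases $J$ has linking number $l(P-k)$ with the rest of the link. Hence $e=2l(P-k)$ in case (1), and $e=2l(P-k)-1$ in case (2). Since
$$\frac{l}{2k}\big(P^2-(P-2k)^2\big)=2l(P-k),$$
the inequalities follow from Lemma \ref{lem:skein}.
\end{proof}

\section{The staircase sum}\label{sec:stair}

\subsection{Construction of the sum}
For an integer $n\ge0$, write $a=\fl{n/2}$ and $b=\lceil n/2\rceil$. For real numbers $\theta\ge0$ and $\rho$, set
$$G_\theta(n,\rho)=\sum_{j=b}^{n-1}\fl{j\theta+\rho}-\sum_{j=0}^{a-1}\fl{j\theta+\rho},
\qquad F_\theta(n)=\min_{\rho\in\R}G_\theta(n,\rho).$$
Both sums have $a$ terms. Hence $G_\theta(n,\rho)$ is a non-negative integer, and it is unchanged when an integer is added to $\rho$. We first describe how $F$ depends on the slope.

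\begin{lemma}\label{lem:wall}
Let $1\le n\le p$. The function $\theta\mapsto F_\theta(n)$ is constant on each chamber and vanishes on the first one. At a wall $l/k$,
$$F_{\theta_+}(n)\le F_{l/k}(n)\le F_{\theta_-}(n)+\fl{\frac{n-1}{k}}.$$
\end{lemma}

\begin{proof}
On a chamber, the integers $\fl{j\theta}$ and the order of the fractional parts of $j\theta$, for $0\le j<n$, are constant. These data determine the set of sequences $(\fl{j\theta+\rho})_{0\le j<n}$ with $0\le\rho<1$, and so they determine $F_\theta(n)$. On the first chamber, $\rho=0$ gives the zero sequence.

For fixed $\rho$ and $j\ge0$, the function $\fl{j\theta+\rho}$ is continuous from the right in $\theta$. Taking $\rho$ optimal for $l/k$ gives the first inequality.

For the second, take $\rho$ optimal for $\theta_-$, and compare $c_j=\fl{j\theta_-+\rho}$ with $c_j'=\fl{jl/k+\rho}$. The indices $j$ for which the fractional part of $jl/k+\rho$ is less than $1/k$ form one residue class $E$ modulo $k$. Since $j\eta<1/k$, we have $c_j=c_j'$ for $j\notin E$, and $c_j'-c_j\in\{0,1\}$ for $j\in E$. At most $\fl{(n-1)/k}+1$ members of $E$ lie in $[0,n-1]$.

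If $c_j\ne c_j'$ for all of these members, then $c_j=\fl{jl/k+\rho-1/k}$ for all $0\le j<n$, and so $F_{l/k}(n)\le F_{\theta_-}(n)$. Otherwise the two sequences differ in at most $\fl{(n-1)/k}$ places, and the two values of $G$ differ by at most this number.
\end{proof}

\subsection{Rational slopes}
For a fraction $l/k$ in lowest terms and $n\geq0$, define
$$\psi(n)=2F_{l/k}(n)-\frac{l}{2k}\,n^2 .$$
Note that $\psi(0)=0$.

\begin{lemma}\label{lem:periodic}
The function $\psi$ extends to an even function on $\Z$ with period $2k$.
\end{lemma}

\begin{proof}
Put $\theta=l/k$. Choose $C_\rho\colon\Z\to\Z$ with $C_\rho(j+1)-C_\rho(j)=\fl{j\theta+\rho}$. Then
$$G_\theta(n,\rho)=C_\rho(n)-C_\rho(a)-C_\rho(b)+C_\rho(0),$$
and we use this formula to define $G$, $F$ and $\psi$ for all $n\in\Z$. Up to an additive constant, $C_{\rho-n\theta}(j)=C_\rho(j-n)$. Therefore $G_\theta(n,\rho-n\theta)=G_\theta(-n,\rho)$, and $\psi$ is even.

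The function $\fl{j\theta+\rho}-j\theta$ has period $k$. So $C_\rho(j)=\theta j^2/2+\kappa j+\Pi(j)$, where $\kappa$ is a constant and $\Pi$ has period $k$. Hence
$$G_\theta(n,\rho)=\theta ab+\Pi(n)-\Pi(a)-\Pi(b)+\Pi(0).$$
Adding $2k$ to $n$ adds $k$ to both $a$ and $b$, and leaves $ab-n^2/4$ unchanged. Thus $G_\theta(n,\rho)-\theta n^2/4$ has period $2k$ for each $\rho$, and so does $\psi$.
\end{proof}

The next lemma connects $F$ with the function $h$ of Section \ref{sec:delta} and with the squares $m_i$.

\begin{lemma}\label{lem:euclid}
If $p$ and $q$ are coprime, then $F_{q/p}(p)=\min h$. For all $p,q\ge1$,
$$F_{q/p}(p)=\sum_{i=1}^N\fl{m_i^2/4}.$$
\end{lemma}

\begin{proof}
Suppose first that $p$ and $q$ are coprime. We claim that
$$h(v)=\sum_{j=0}^{p-1}\left|\fl{\frac{jq-v}{p}}\right|.$$
Both sides equal $g$ at $v=0$. On passing from $v$ to $v+1$, exactly one floor drops by one, namely the one with $jq\equiv v\pmod p$. Its absolute value rises exactly when $v\ge jq$, that is, when $v\in S$. This proves the claim.

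It follows that $h(v)\ge G_{q/p}(p,-v/p)\ge F_{q/p}(p)$. Conversely, take an optimal $\rho$. Rounding $\rho$ down to a multiple of $1/p$ changes none of the floors. After adding an integer to $\rho$, we may assume that the floor with $j=\fl{p/2}$ is zero. The floors are non-decreasing in $j$, so $G_{q/p}(p,\rho)$ is then the sum of their absolute values, which is $h(-p\rho)$. Hence $F_{q/p}(p)=\min h$.

In particular, $f(p,q)=F_{q/p}(p)$ is symmetric in coprime $p,q\ge1$. The definition of $G$ gives $G_{\theta+1}(n,\rho)=G_\theta(n,\rho)+ab$. Therefore $f(p,q)=f(p,q-p)+\fl{p^2/4}$ for $q\ge p$. Since $f(1,0)=0$, the formula follows in the coprime case.

In general write $(p,q)=(rk,rl)$ with $r=\gcd(p,q)$. Since $\sum m_i^2=pq$, the formula says that $\psi(rk)=-\frac12\#\{i: m_i\text{ is odd}\}$. The squares for $(p,q)$ are those for $(k,l)$ enlarged by the factor $r$. By Lemma \ref{lem:periodic}, $\psi(rk)$ equals $0$ for even $r$ and $\psi(k)$ for odd $r$. So the general case follows from the coprime case.
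\end{proof}

\section{Khovanov width}\label{sec:width}

\subsection{A lower bound for the $\delta$-grading}
We move the slope through the chambers from left to right. The following theorem replaces the left inequality of \eqref{eq:DL}.

\begin{theorem}\label{thm:lower}
Fix $p\ge1$.
\begin{enumerate}
\item If $\theta$ lies in a chamber and $1\le n\le p$, then
$$\dmin(K(\theta,n))\ge2F_\theta(n)-1.$$
\item If $l/k$ is a wall in lowest terms, $r\geq 1$ and $rk\le p$, then
$$\dmin(T(rk,rl))\ge2F_{l/k}(rk)-r.$$
\end{enumerate}
\end{theorem}

\begin{proof}
Statement (1) holds in the first chamber, where the knots are trivial and $F$ vanishes. Suppose that it holds in the chamber to the left of a wall $l/k$. We prove (2) for this wall and (1) for the chamber to its right. Since a bounded interval contains finitely many walls, the theorem will follow.

All pairs $(n,t)$ below satisfy $n\ge0$, $t\ge0$ and $n+tk\le p$. Put $\nu(n)=\fl{(n-1)/k}$ for $n\ge1$, and $\nu(0)=0$. By Lemma \ref{lem:periodic}, $\psi$ takes a single value at the numbers
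$$n+tk,\qquad |n-k|+(t-1)k,\qquad |n-2k|+tk,$$
since they are congruent up to sign modulo $2k$.

First we show by induction on $t$ that
\begin{equation}\label{eq:claimA}
d^-(n,t)\ge\psi(n+tk)-t-1-2\nu(n).
\end{equation}
For $t=0$ and $n=0$ both sides equal $-1$. For $t=0$ and $n\ge1$, the hypothesis and Lemma \ref{lem:wall} give
$$\dmin(K_n^-)\ge2F_{\theta_-}(n)-1\ge2F_{l/k}(n)-2\nu(n)-1,$$
which is \eqref{eq:claimA}. Now let $t\ge1$. If $n=0$, then Lemma \ref{lem:short} gives
$$d^-(0,t)=d^-(k,t-1)-1\ge\psi(tk)-t-1.$$
If $n\ge1$, then $\nu(n+k)=\nu(n)+1$ and $\nu(|n-k|)\le\nu(n)$. By induction,
\begin{align*}
d^-(n+k,t-1)+1&\ge\psi(n+tk)-t-2(\nu(n)+1)+1,\\
d^-(|n-k|,t-1)-1&\ge\psi(n+tk)-t-2\nu(n)-1.
\end{align*}
Both right sides equal the right side of \eqref{eq:claimA}, so \eqref{eq:minus} completes the induction.

Next we show by induction on $n$, for all $t$ at once, that
\begin{equation}\label{eq:claimB}
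d^+(n,t)\ge\psi(n+tk)-t-1.
\end{equation}
If $n\le k$, then $\nu(n)=0$, and this follows from \eqref{eq:claimA} and Lemma \ref{lem:short}. If $n>k$, then $n-k$ and $|n-2k|$ are smaller than $n$. By induction, both $d^+(n-k,t+1)+1$ and $d^+(|n-2k|,t)$ are at least $\psi(n+tk)-t-1$. Now apply \eqref{eq:plus}.

Taking $(n,t)=(k,r-1)$ in \eqref{eq:claimB} gives (2). Taking $t=0$ and using Lemma \ref{lem:wall} gives
$$\dmin(K_n^+)\ge2F_{l/k}(n)-1\ge2F_{\theta_+}(n)-1,$$
which is (1) for the next chamber.
\end{proof}

\subsection{Links with several components}
Proposition \ref{prop:floer} and Lemma \ref{lem:euclid} show that part (2) of Theorem \ref{thm:lower} is sharp for knots. For links we use the maps induced by oriented cobordisms. Up to sign, these depend only on the isotopy class of the cobordism relative to its boundary, and a cobordism of Euler characteristic zero preserves both gradings \cite{Jacobsson}. A closed torus induces multiplication by $\pm2$ on the homology of the empty link \cite{Tanaka}.

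\begin{lemma}\label{lem:links}
If $r=\gcd(p,q)$, then $\dmin(T(p,q))\le2F_{q/p}(p)-r+2\fl{r/2}$.
\end{lemma}

\begin{proof}
We work over $\Q$ and write $(p,q)=(rk,rl)$. Let $\Gamma_r$ consist of $r$ parallel copies of $\gamma$ with alternating orientations. By \eqref{eq:reverse},
$$\dmin(T(p,q))=\dmin(\Gamma_r)+2kl\fl{r^2/4}.$$
The products of $\gamma$ with a cup and with a cap give cobordisms $\Gamma_r\to\Gamma_{r+2}\to\Gamma_r$ made of annuli. For $r\ge1$ we can place the cup and the cap so that they form a zigzag, and the composite is then isotopic to the identity. Hence $Kh(\Gamma_r)$ injects into $Kh(\Gamma_{r+2})$, preserving gradings.

Let $r$ be odd. By Proposition \ref{prop:floer} and Lemma \ref{lem:euclid},
$$\dmin(\Gamma_r)\le\dmin(T(k,l))\le2F_{l/k}(k)-1.$$
Lemma \ref{lem:periodic} gives $2F_{l/k}(p)=2F_{l/k}(k)+2kl\fl{r^2/4}$, so $\dmin(T(p,q))\le2F_{l/k}(p)-1$.

Let $r$ be even. Two copies of the annulus bounded by $\Gamma_2$ form a torus, so $Kh^{0,0}(\Gamma_2)\ne0$ and $\dmin(\Gamma_r)\le0$. Lemma \ref{lem:periodic} gives $2F_{l/k}(p)=klr^2/2$, so $\dmin(T(p,q))\le2F_{l/k}(p)$.
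\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $F=F_{q/p}(p)$. Theorem \ref{thm:lower} and Lemma \ref{lem:links} give
$$2F-r\le\dmin(T(p,q))\le2F-r+2\fl{r/2}.$$
The squares satisfy $\sum m_i^2=pq$ and $\sum m_i=p+q-r$. So Proposition \ref{prop:top} reads
$$\dmax(T(p,q))=\sum_{i} m_i(m_i-1)-r+2 .$$
For every integer $m$ we have $m(m-1)/2-\fl{m^2/4}=\fl{(m-1)^2/4}$. By Lemma \ref{lem:euclid}, it follows that
$$\tfrac12\big(\dmax(T(p,q))-(2F-r)\big)+1=W(p,q)+2 .$$
This proves both inequalities of the theorem. They coincide when $r=1$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Torus knots}
For $T(p,bp+1)$ there are $b$ squares of side $p$, and all the other squares have side $1$. Hence
$$w\big(T(p,bp+1)\big)=b\fl{\frac{(p-1)^2}{4}}+2 .$$
For three-strand torus knots the formula gives $w(T(3,q))=\fl{q/3}+2$, in agreement with \cite{Turner}. Some further values are listed below.
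$$
\begin{array}{c|c|c}
\text{knot}&m_1,\dots,m_N&w\\ \hline
T(4,5)&4,1,1,1,1&4\\
T(5,7)&5,2,2,1,1&6\\
T(5,8)&5,3,2,1,1&7\\
T(7,10)&7,3,3,1,1,1&13\\
T(8,13)&8,5,3,2,1,1&19
\end{array}
$$

The inequality $w-2\le g_T$ contained in \eqref{eq:DL} now reads $W(p,q)\le g_T(T(p,q))$ for torus knots. Knot Floer homology gives the same bound, since $W(p,q)=g-\min h$. So the Khovanov width cannot improve this bound for any choice of coefficients. Our argument changes the diagram after every resolution, and it does not decide whether the bound is attained.

\subsection{Torus links}

\begin{proof}[Proof of Corollary \ref{cor:main}]
A $2a\times2ab$ rectangle is cut into $b$ squares of side $2a$. Thus $W(2a,2ab)=a(a-1)b$, and the upper bound of Theorem \ref{thm:main} equals the lower bound \eqref{eq:stosic}.

For the second statement, let $p\le q$. Each term of $W(p,q)$ lies between $m_i^2/4-m_i/2$ and $m_i^2/4$, and $\sum m_i=p+q-r$. By Theorem \ref{thm:main},
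$$\frac{pq}{4}-\frac{p+q}{2}+2\le w\big(T(p,q)\big)\le\frac{pq}{4}+2 .$$
The crossing number of $T(p,q)$ is $(p-1)q$ \cite{Murasugi}, so the ratio tends to $1/4$ as $p\to\infty$, uniformly in $q\ge p$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFLZ} S.~Baader, P.~Feller, L.~Lewark and R.~Zentner, \emph{Khovanov width and dealternation number of positive braid links}, Math. Res. Lett. \textbf{26} (2019); arXiv:1610.04534.

\bibitem{Batson} J.~Batson, \emph{Nonorientable slice genus can be arbitrarily large}, Math. Res. Lett. \textbf{21} (2014).

\bibitem{BL} M.~Borodzik and C.~Livingston, \emph{Heegaard Floer homology and rational cuspidal curves}, Forum Math. Sigma \textbf{2} (2014).

\bibitem{CK} A.~Champanerkar and I.~Kofman, \emph{Spanning trees and Khovanov homology}, Proc. Amer. Math. Soc. \textbf{137} (2009).

\bibitem{CKS} A.~Champanerkar, I.~Kofman and N.~Stoltzfus, \emph{Graphs on surfaces and Khovanov homology}, Algebr. Geom. Topol. \textbf{7} (2007).

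\bibitem{DL} O.~T.~Dasbach and A.~M.~Lowrance, \emph{Turaev genus, knot signature, and the knot homology concordance invariants}, Proc. Amer. Math. Soc. \textbf{139} (2011).

\bibitem{Dowlin} N.~Dowlin, \emph{A spectral sequence from Khovanov homology to knot Floer homology}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem{FK} P.~Feller and D.~Krcatovich, \emph{On cobordisms between knots, braid index, and the Upsilon-invariant}, Math. Ann. \textbf{369} (2017).

\bibitem{FG} C.~Frohman and R.~Gelca, \emph{Skein modules and the noncommutative torus}, Trans. Amer. Math. Soc. \textbf{352} (2000).

\bibitem{GLV} J.~E.~Greene, S.~Lewallen and F.~Vafaee, \emph{$(1,1)$ L-space knots}, Compos. Math. \textbf{154} (2018).

\bibitem{Jacobsson} M.~Jacobsson, \emph{An invariant of link cobordisms from Khovanov homology}, Algebr. Geom. Topol. \textbf{4} (2004).

\bibitem{JLPZ} K.~Jin, A.~M.~Lowrance, E.~Polston and Y.~Zheng, \emph{On the Turaev genus of torus knots}, J. Knot Theory Ramifications \textbf{26} (2017).

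\bibitem{Khovanov} M.~Khovanov, \emph{A categorification of the Jones polynomial}, Duke Math. J. \textbf{101} (2000).

\bibitem{Patterns} M.~Khovanov, \emph{Patterns in knot cohomology, I}, Experiment. Math. \textbf{12} (2003).

\bibitem{Lee} E.~S.~Lee, \emph{An endomorphism of the Khovanov invariant}, Adv. Math. \textbf{197} (2005).

\bibitem{Mellit} A.~Mellit, \emph{Homology of torus knots}, Geom. Topol. \textbf{26} (2022).

\bibitem{Murasugi} K.~Murasugi, \emph{On the braid index of alternating links}, Trans. Amer. Math. Soc. \textbf{326} (1991).

\bibitem{OS} P.~Ozsv\'ath and Z.~Szab\'o, \emph{On knot Floer homology and lens space surgeries}, Topology \textbf{44} (2005).

\bibitem{Ren} Q.~Ren, \emph{Lee filtration structure of torus links}, arXiv:2305.16089.

\bibitem{Stosic} M.~Sto\v{s}i\'c, \emph{Khovanov homology of torus links}, Topology Appl. \textbf{156} (2009).

\bibitem{Tanaka} K.~Tanaka, \emph{Khovanov--Jacobsson numbers and invariants of surface-knots derived from Bar-Natan's theory}, Proc. Amer. Math. Soc. \textbf{134} (2006).

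\bibitem{Turner} P.~Turner, \emph{A spectral sequence for Khovanov homology with an application to $(3,q)$-torus links}, Algebr. Geom. Topol. \textbf{8} (2008).

\bibitem{Wehrli} S.~Wehrli, \emph{A spanning tree model for Khovanov homology}, J. Knot Theory Ramifications \textbf{17} (2008).

\end{thebibliography}

\end{document}
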